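\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\ep}{\varepsilon}
\newcommand{\Pf}{\noindent{\it Proof.} }
\newcommand{\QED}{\hfill Q.E.D.\medskip}

\begin{document}

\title[Teardrop singularities of embedded flows]
{Teardrop singularities of embedded Lagrangian mean curvature flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Sigma_t$ be an almost calibrated Lagrangian mean curvature flow in $\C^2$. A singularity is called a teardrop if a tangent flow there consists of two planes meeting along a line. In Joyce's programme, teardrops are expected to form only where the surface intersects itself. We disprove this expectation. We construct a flow with arbitrarily small Lagrangian angle which is embedded at all times before its first singular time, and all of whose singularities at that time are teardrops. We then show that its smooth non-flat blow-up flows are translating solitons.
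\end{abstract}
\maketitle

\section{Introduction}

Let $z_k=x_k+iy_k$, $k=1,2$, be the coordinates of $\C^2$, let $J$ be its complex structure, and let $\Omega=dz_1\wedge dz_2$. The Lagrangian angle $\theta$ of an oriented Lagrangian surface $\Sigma$ is defined by
$$\Omega|_\Sigma=e^{i\theta}d\mu ,$$
and the mean curvature vector is $H=J\nabla\theta$. The surface is almost calibrated if $\inf\cos\theta>0$. The form ${\rm Re}\,\Omega$ is the K\"ahler form of a second orthogonal complex structure, and the K\"ahler angle $\alpha$ of $\Sigma$ for this structure satisfies $\cos\alpha=\cos\theta$. Almost calibrated Lagrangian surfaces are therefore symplectic surfaces in the sense of \cite{HL}.

Neves \cite{N} proved that the tangent flows of an almost calibrated mean curvature flow in $\C^2$ are unions of Lagrangian planes. One speaks of a {\it teardrop singularity} if a tangent flow consists of two planes which meet along a line. Such planes have different angles, so this tangent flow is not special Lagrangian.

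Joyce \cite[Conjecture 3.33]{J} proposed that teardrops are caused by obstructions in Floer theory, which come from holomorphic discs with a corner at a double point. Accordingly, it has been expected that {\it a tangent flow which is not special Lagrangian can occur only if the flow fails to be embedded near the singularity}; see \cite[Section 1]{Sz}. Sz\'ekelyhidi \cite[Theorem 6]{Sz} confirmed this for the teardrops which he calls nondegenerate, for rational graded flows in $\C^2$ with bounded area ratios. The singularities constructed in \cite{Sz} and \cite{SS} have special Lagrangian tangent flows.

We show that the expectation fails in general. Put
$$P_\psi=e^{i\psi}\R\times\R,\qquad E=\{z_1=0,\ y_2=0\}.$$
For $0<\psi<\pi/2$ the planes $P_\psi$ and $P_{-\psi}$ have angles $\pm\psi$ and meet along the line $E$.

\begin{theorem}\label{main}
For every $\delta>0$ there is a smooth Lagrangian mean curvature flow $\Sigma_t\subset\C^2$, $0\le t<T<\infty$, with bounded curvature on compact time intervals, which has the following properties.
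\begin{enumerate}
\item Every $\Sigma_t$ is a proper embedding of $\R^2$, with $|\theta|<\delta$ and entropy less than $2+\delta$.
\item The curvature blows up at time $T$ at some point of $\C^2$.
\item At each such point the tangent flow is unique. It is $P_\psi\cup P_{-\psi}$ with multiplicity one, for some $0<\psi<\delta$.
\end{enumerate}
\end{theorem}

The surface $\Sigma_0$ is obtained from a translating soliton of Joyce, Lee and Tsui \cite{JLT} by a compactly supported Hamiltonian isotopy. The theorem shows that the nondegeneracy hypothesis in \cite[Theorem 6]{Sz} cannot be removed. Products with $\R^{n-2}$ give embedded examples in every $\C^n$, $n\geq2$.

Whether translating solitons can model singularities was asked in \cite{NT}, and a negative answer for symplectic flows was conjectured in \cite{HL2}. Using the theorem of Lotay, Schulze and Sz\'ekelyhidi \cite{LSS}, we find that embeddedness does not exclude them.

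\begin{theorem}\label{trans}
At a singular point of the flow in Theorem \ref{main}, every smooth non-flat blow-up flow is a translating soliton. Such blow-up flows exist.
\end{theorem}

Like Han and Li \cite{HL}, we weight area by $1/\cos\alpha$ and control a surface through the scalar equation of its K\"ahler angle. The Gaussian version of their functional $L=\int\frac1{\cos\alpha}d\mu$, which goes back to \cite{CL} and \cite{Wa}, determines our blow-up limits. The angle itself serves as a barrier for the distance between two sheets, and it prescribes the rate at which the area between them decreases.

The soliton consists of two nearly flat sheets which are being joined by a fast moving tip. We perturb the sheets far ahead of the tip, so that they would cross at a certain time. If the tip arrives early, the flow stays smooth and embedded. If it arrives late, it does not. We take the borderline flow, as in the construction of degenerate neckpinches in \cite{AAG}. The main work is to show that its sheets do not merely graze each other. For this we use a Campanato type iteration with exact solutions of the heat equation, together with an argument adapted from \cite[Theorem B]{N}.

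Our surfaces are not compact, and the singularity occurs at a borderline value of a parameter. We make no claim about closed surfaces or about generic flows.

\section{The initial surfaces}

We identify $E$ with $\R$ through $x_2$, and we use the reflections
$$\iota(z)=(-z_1,z_2),\qquad \kappa(z)=(-\bar z_1,\bar z_2).$$
For a flow $\Sigma_t$ we write
$$\rho_{p,t_0}=\frac{e^{-|z-p|^2/4(t_0-t)}}{4\pi(t_0-t)},\qquad
\Theta(p,t_0;r)=\int_{\Sigma_{t_0-r^2}}\rho_{p,t_0}\,d\mu .$$
The Gaussian ratio $\Theta(p,t_0;r)$ is nondecreasing in $r$ \cite{H}, and its limit as $r\to0$ is the density $\Theta(p,t_0)$. The entropy of a surface is the supremum of its Gaussian integrals over all centers and scales.

We first recall the soliton of \cite{JLT}, in the form given in \cite{NT}. Let $W$ solve
$$W''=(1+W'^2)(W-\xi W'),\qquad W(0)=b>0,\quad W'(0)=0 .$$
The function $D=W-\xi W'$ satisfies $D'=-\xi(1+W'^2)D$, so $0<D\le be^{-\xi^2/2}$. Also $\vartheta=\arctan W'$ satisfies $\vartheta'=D$. Hence, for small $b$, $W$ is an even function on $\R$, and $\vartheta$ increases from $-\phi$ to $\phi$ with $0<\phi\le2b$. We fix $b$ so that $\phi\le1/10$ and $2\phi<\delta$, and put $a=\tan\phi$. Since $(W/\xi)'=-D/\xi^2$, we have $W>a|\xi|$. The difference decays at infinity, with all its derivatives, faster than any power.

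With $w(\xi)=\xi+iW(\xi)$, let $\mathcal J$ be the surface
$$F(\xi,\sigma)=\Big(\sigma w,\ \tfrac12(\sigma^2-|w|^2)+i\vartheta\Big),\qquad(\xi,\sigma)\in\R^2 .$$
The vectors $F_\xi=(\sigma w',-\bar ww')$ and $F_\sigma=(w,\sigma)$ are Hermitian orthogonal, and $\Omega(F_\xi,F_\sigma)=w'(\sigma^2+|w|^2)$. So $\mathcal J$ is Lagrangian with $\theta=\vartheta=y_2$, and it translates with velocity $-\partial_{x_2}$. Moreover
\begin{equation}\label{sym}
F(\xi,-\sigma)=\iota F(\xi,\sigma),\qquad F(-\xi,\sigma)=\kappa F(\xi,\sigma).
\end{equation}
For any immersion satisfying (\ref{sym}) we consider the two halves
$$U=\{\xi\geq0\},\qquad V=\{\sigma\geq0\}.$$
On $\partial V$ we have $z_1=0$, and on $\partial U$ we have $x_1=y_2=\theta=0$. We call $F(0,0)\in E$ the {\it tip}.

\begin{lemma}\label{soliton}
The surface $\mathcal J$ is properly embedded, its curvature tends to zero at infinity, and its entropy is at most $2$. There is $c>0$ such that $|\mathcal J\cap B_r(p)|\le\frac32\pi r^2$ for $r\le c(1+|z_1(p)|)$.
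\end{lemma}

\Pf Two parameters have the same $(x_1,x_2)$ only if they are equal or opposite. Opposite parameters have opposite values of $y=(\sigma W,\vartheta)$, and $|y|\geq c(1+|z_1|)$ outside a neighborhood of $(0,0)$. So $\mathcal J$ is embedded. Its area element is $|w'|(\sigma^2+|w|^2)$, while the Jacobian of $(x_1,x_2)$ is $\sigma^2+|w|^2-WD$. Their ratio is at most $1.1$ outside a compact set. There, a ball as in the statement contains at most one point over each $(x_1,x_2)$. This gives the area estimate, and it also shows that all area ratios are bounded. Differentiating $F$ twice gives $|A|\le C(1+|\sigma|)/(\sigma^2+|w|^2)$. Finally, $|t|^{-1/2}(\mathcal J-t\partial_{x_2})$ tends to $P_\phi\cup P_{-\phi}$ as $t\to-\infty$, so the entropy bound follows from monotonicity. \QED

Next we choose the perturbation. For $v\in C_c^\infty(\R^2)$, let $h$ be the bounded solution of the heat equation on $P_\phi$ with initial value $\phi+\partial_{x_2}v(x_1,x_2)$.

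\begin{lemma}\label{heat}
There are $t_1>0$ and $v$, even in $x_1$ and vanishing for $x_1=0$, such that the following holds on $E$. We have $h>0$ for $t<t_1$, the function $h(\cdot,t_1)$ has a zero, and $\partial_th<0$ at each of its zeros.
\end{lemma}

\Pf Take $v=M\chi(x_1)\zeta(x_2)$, where $\chi,\zeta\in C_c^\infty(\R)$, $\chi$ is even and equals $x_1^2$ near $0$, and $\min\zeta'=-1$. On $E$ we have $h=\phi+Mm(t)n(x_2,t)$, where $m(0)=0$, $m'(0)=2\cos^2\phi$, and $n$ is the heat flow of $\zeta'$. The first time $t_1$ at which $h$ vanishes on $E$ tends to $0$ as $M\to\infty$. The zeros at that time are minimum points of $n$. Hence $\partial_th/M=m'n+m\,\partial_tn$ tends to $-2\cos^2\phi$ there. It suffices to take $M$ large. \QED

We fix $v$, and put $T_1=2t_1$ and $I=[t_1/10,5t_1]$. For small $\ep>0$ and $\mu\in I$, translate $\ep\mathcal J$ along $E$ so that its tip is at $\mu/\ep$. Over any fixed ball of the $(x_1,x_2)$-plane, $\xi^2\geq c\ep^{-2}$ on this surface. So there it is the union of two graphs $y=\pm\nabla u$, where $u$ is even in $x_1$ and
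$$u=\tfrac a2x_1^2+\ep\phi x_2+o(\ep^2)\quad\hbox{in every }C^k .$$
Replacing $u$ by $u+\ep v$ gives a Lagrangian surface $\Sigma_0=\Sigma_0^{\ep,\mu}$, which still satisfies (\ref{sym}). Below, $c$ and $C$ do not depend on $\ep$ or $\mu$, and $o(1)$ is uniform in $\mu$.

\begin{proposition}\label{initial}
For small $\ep$ the surface $\Sigma_0$ has the following properties.
\begin{enumerate}
\item It is properly embedded, and $|A|\to0$ at infinity.
\item $|\theta|\le2\phi$ and $|y_2|\le C\ep$ everywhere, $\theta\geq0$ on $U$, $y_1\geq\tan(\phi/2)|x_1|$ on $V$, and $x_1\geq0$ on $U\cap V$.
\item $|y_2-\ep\theta|\le C\ep(x_1^2+\ep)$, and $y_2=\ep\theta$ outside $B_C(0)$.
\item $|\Sigma_0\cap B_r(p)|\le\frac32\pi r^2$ for $r\le c(\ep+|z_1(p)|)$.
\item Its entropy is at most $2+o(1)$.
\end{enumerate}
\end{proposition}

\Pf For the translate of $\ep\mathcal J$ all of this follows from the formula for $F$ and from Lemma \ref{soliton}. On the perturbed part of $U$ we have
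$$y_1=(a+O(\ep))x_1,\quad y_2=\ep\phi+\ep\,\partial_{x_2}v+o(\ep^2),\quad\theta=\phi+O(\ep),$$
and $|\partial_{x_2}v|\le Cx_1^2$. In particular $|y|\geq c(\ep+|z_1|)$ there. This gives (1)--(4).

For (5), the perturbation moves points by $O(\ep)$ and multiplies the area element by $1+O(\ep)$. So it changes Gaussian integrals of scale $r\geq\sqrt\ep$ by $o(1)$. The same is true for $r\le\sqrt\ep$ if the center has distance at least $1$ from the perturbed part. For the remaining centers, the surface in the surrounding unit ball lies in two graphs which are $C^1$-close to planes. The rest contributes $o(1)$. \QED

\section{Equations of the K\"ahler angle along the flow}

Let $\Sigma_t$ be the mean curvature flow from $\Sigma_0$, on the maximal interval on which its curvature is bounded locally in time. We use the standard existence, uniqueness \cite{CY} and continuous dependence of such flows. The flow is proper and Lagrangian \cite{Sm}, and by uniqueness it satisfies (\ref{sym}). Its entropy, and hence its area ratios, remain bounded by Proposition \ref{initial}. We call a solution of $(\partial_t-\Delta)f=0$ {\it caloric}.

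\begin{proposition}\label{equations}
The functions $\theta$, $x_k$, $y_k$ and $|z_k|^2+2t$ are caloric, and
\begin{equation}\label{sec}
(\partial_t-\Delta)\frac1{\cos\alpha}\le-|H|^2 .
\end{equation}
For $t<r^2$ the function
$$\Psi_r=\frac{2r^2}{r^2-t}\exp\frac{|z|^2}{4(r^2-t)}$$
satisfies $(\partial_t-\Delta)\Psi_r\geq0$.
\end{proposition}

\Pf The equations for $\theta$ and the coordinates are well known \cite{Sm}. On a Lagrangian surface $|\nabla x_k|^2+|\nabla y_k|^2=1$, so $(\partial_t-\Delta)|z_k|^2=-2$. Since $\sec''\geq1$ and $|\nabla\theta|=|H|$, we get (\ref{sec}). A direct computation gives $(\partial_t-\Delta)\Psi_r=\Psi_r|z^\perp|^2/4(r^2-t)^2$. \QED

By Huisken's formula, $\int f\rho_{p,t_0}d\mu$ is nonincreasing for every nonnegative subsolution $f$ of polynomial growth. In particular (\ref{sec}) gives
\begin{equation}\label{L}
L(t):=\int_{\Sigma_t}\frac{\rho_{p,t_0}}{\cos\alpha}\,d\mu,\qquad
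L'(t)\le-\int_{\Sigma_t}|H|^2\rho_{p,t_0}\,d\mu .
\end{equation}

\begin{lemma}\label{signs}
The inequalities in Proposition \ref{initial}(2) hold for all $t$. Moreover $\theta>0$ for $\xi>0$, and $y_1>0$ for $\sigma>0$.
\end{lemma}

\Pf Apply the maximum principle to $\theta$ and $y_2$ on the whole surface, to $\theta$ on $U$, to $y_1\pm\tan(\phi/2)x_1$ on $V$, and to $x_1$ on $U\cap V$. In the last three cases the function vanishes on the boundary. All of them grow at most linearly. The strict inequalities follow from the strong maximum principle. \QED

In particular the whole flow lies in the double wedge
\begin{equation}\label{wedge}
|y_1|\geq\tan(\phi/2)|x_1|,
\end{equation}
and $x_1y_1\geq0$ on $U$. We now study the curve $\partial V\subset\{z_1=0\}$. Let $s(t)\in E$ be the position of the tip.

\begin{lemma}\label{axis}
The arc $\{\sigma=0,\ \xi>0\}$ is a graph $y_2=g(x_2,t)$ over $x_2<s(t)$, and $s$ is nonincreasing. The area $S(x,t)=\int_x^{s(t)}g\,dx_2$ satisfies
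\begin{equation}\label{St}
\partial_tS=-\theta .
\end{equation}
As long as the flow is embedded, $g>0$. If in addition $s\geq x$ during $[t',t'']$ and $g\le\phi r/8$ on $[x-r,x]\times[t',t'']$, then
\begin{equation}\label{area}
S(x-r,t')\geq\frac\phi8\,(t''-t').
\end{equation}
\end{lemma}

\Pf By (\ref{sym}), along the arc $F_\sigma$ has direction $(e^{i\theta_1},0)$ and $-F_\xi$ has direction $(0,e^{i\theta_2})$, with $\theta=\theta_1+\theta_2$. Lemma \ref{signs} gives $\phi/2\le\theta_1\le\pi/2$ and $0<\theta\le2\phi$. So $-\pi/2<\theta_2\le3\phi/2$, and the arc is a graph with $\partial_xg=\tan\theta_2$. It extends to $x_2=-\infty$ by properness.

Let $\gamma(\tau)$ be the arclength parametrization in the $z_2$-plane, directed towards the tip. Its velocity under the flow is $i\theta_\tau\gamma_\tau$. At the tip $\gamma_\tau=-i$ and $\theta_\tau\le0$, so $s'\le0$. Elsewhere $\partial_tg=\partial_x\theta$. Since $g=\theta=0$ at the tip, (\ref{St}) follows.

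The other half of $\partial V$ is the graph of $-g$. So a zero of $g$ is a double point, and $g>0$ by continuity while the flow is embedded. Finally, $\theta_2\geq\tan\theta_2-4\phi^3$ in the above range, so $\theta\geq\phi/4+\partial_xg$. With (\ref{St}) this gives
$$\frac d{dt}\int_{x-r}^xS\le-\frac{\phi r}4+g(x-r,t)\le-\frac{\phi r}8 .$$
Since $S\geq0$ and $S$ decreases in $x$, we obtain (\ref{area}). \QED

\section{Limits of the rescaled flows}

Limits are taken in the sense of integral Brakke flows \cite{I}, after passing to subsequences. We use three standard facts. Gaussian densities are upper semicontinuous; in particular, a limit of spacetime points of the flows has density at least $1$ in the limit flow. Convergence is smooth wherever the limit is a plane of multiplicity one \cite{Wh}. Finally, the limit of the initial measures dominates the limit from the right of the later measures.

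\begin{lemma}\label{planes}
Let $\mathcal M$ be a limit of translations and parabolic dilations of our flows. Every tangent flow of $\mathcal M$, and every blow-down if $\mathcal M$ is ancient, is for $t<0$ a static sum of Lagrangian planes with angles in $[-2\phi,2\phi]$.
\end{lemma}

\Pf By (\ref{L}), the spacetime measures $|H|^2\rho\,d\mu\,dt$ of the approximating flows have bounded mass. A weak limit of them on $\{t<0\}$ has small mass near $t=0$ and near $t=-\infty$. So a diagonal sequence converges to the given self-similar flow, with $\iint|H|^2\rho\to0$ on compact time intervals. That flow is therefore a static stationary cone.

We may choose a time at which $\int|H|^2\to0$ on compact sets. By \cite[Proposition 5.1]{N}, Lagrangians with this property, with bounded area ratios and with bounded angles, subconverge to a finite sum of special Lagrangian integral currents, whose angles are limits of values of $\theta$. Here these currents are cones. A special Lagrangian cone in $\C^2$ is a complex curve for some orthogonal complex structure, so it is a sum of planes. \QED

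By a {\it rescaling} we mean a parabolic dilation of one of our flows about a point of $E$ and a time before which the flow is embedded. We consider it only for $t<0$. The symmetries and the sign conditions of Section 3, as well as Lemma \ref{axis}, hold for rescalings.

\begin{lemma}\label{two}
Suppose that rescalings converge to a static sum of one or two Lagrangian planes through a point $p$, with angles in $[-2\phi,2\phi]$. Suppose that $|y_2-y_2(p)|\le\frac\phi{10}|z-p|$ on these planes. Then $p\in E$, and the limit is $P_\psi+P_{-\psi}$ with $\phi/2\le\psi\le2\phi$.
\end{lemma}

\Pf The projection of each plane to the $z_1$-plane lies in (\ref{wedge}). It is not a point, because the plane is Lagrangian. So it is a line through $0$, and the plane is a product $e^{i\psi}\R\times m$. The line $m$ makes an angle at most $\phi/5$ with the real direction. Hence we may take $\phi/2\le|\psi|\le3\phi$.

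The image of this plane under $\kappa$ is $e^{-i\psi}\R\times\bar m$. It is a different plane, and it belongs to the limit. So there are exactly two planes, and we may assume $\psi>0$. Both contain $p$, so $p\in E$.

If $m\neq\R$, choose $\zeta\in m$ with ${\rm Im}\,\zeta<0$. Near $(0,\zeta)$ the convergence is smooth, so the surfaces are single $\iota$-invariant graphs there. They thus contain points of $\partial V$ with $y_2<0$. Since $g>0$, these points have $\xi<0$. At such points $F_\sigma$ lies in $\{x_1\le0,\ y_1\geq0\}$, which contradicts $0<\psi<\pi/2$. So $m=\R$, and then $\psi\le2\phi$. \QED

The next lemma says that if the height $y_2$ is small and the tip has not yet passed, then the two sheets are separate.

\begin{lemma}\label{flat}
Let $\ep_j\to0$, and let $\Sigma^j_t$, $-b_j<t<0$, be rescalings with $b_j\to b\in(0,\infty)$. Suppose that $s_j(t)\geq0$ and $|y_2|\le\eta_j(1+|z|)$, where $\eta_j\to0$. Then a subsequence converges to a static flow $P_\psi+P_{-\psi}$ with $\phi/2\le\psi\le2\phi$. Moreover $\partial U^j_t$ leaves every compact subset of $\C^2\times(-b,0)$, and $U^j_t\to P_\psi$ smoothly on such subsets.
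\end{lemma}

\Pf The points of $\partial V$ over $x_2=0$ tend to the origin, so the limit has density at least $1$ at $(0,0)$. Its Gaussian ratios are at most $2$, and it lies in $\{y_2=0\}$. By Lemmas \ref{planes} and \ref{two}, a tangent flow at $(0,0)$ is $P_\psi+P_{-\psi}$. So all Gaussian ratios at $(0,0)$ equal $2$. The limit is then self-similar and equals this tangent flow. The convergence is smooth away from $E$.

Let $t_j\to t\in(-b,0)$. On $\Sigma^j_{t_j}$ let $\beta_j$ be the primitive of $\sum(x_kdy_k-y_kdx_k)$ which vanishes on $\partial U$. It is even under $\iota$ and odd under $\kappa$, and $|\nabla\beta_j|=|z^\perp|$. The two reflections permute the four half-planes of the limit transitively. So there are numbers $d_j\geq0$ such that
\begin{equation}\label{beta}
|\beta_j|-d_j\to0
\end{equation}
locally uniformly away from $E$.

We claim that (\ref{beta}) also holds locally uniformly across $E$. Every domain $G$ in the surface satisfies $|G|\le C\int_G{\rm Re}\,\Omega\le C|\partial G|^2$. Hence intrinsic balls of radius $r$ have area at least $cr^2$. On the other hand, within a fixed bounded set, the part of the surface at distance less than $\tau$ from $E$ has area at most $C\tau$. So for $\tau\ll r^2$ every such ball contains a point at distance at least $\tau$ from $E$. Since $|\nabla\beta_j|\le|z|$ and $r$ is arbitrary, the claim follows.

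On the graph of $g$ we have $\beta_j=x_2g+2S$. By (\ref{area}), its value over $x_2=-1$ is at least $\phi|t|/4-o(1)$. Hence $\liminf d_j>0$. As $\beta_j=0$ on $\partial U$, this boundary leaves every bounded set.

Thus $U^j_t$ is locally a flow without boundary. It lies in $\{x_1y_1\geq0\}$, and its image under $\kappa$ is the other half of the surface. So it converges to $P_\psi$ with multiplicity one, and the convergence is smooth. \QED

\section{Points of density two}

We call $(p,t^*)$, $0<t^*\le T_1$, a {\it contact point} if the flow is smooth and embedded on $[0,t^*)$ and $\Theta(p,t^*)\geq2$. To locate such points we use the quantity
$$e(r)=\frac1r\Big(|z_1(p)|+\sup\big\{|y_2(z)|:\ z\in\Sigma_t,\ |z-p|\le r,\ t^*-r^2\le t<t^*\big\}\Big).$$
It makes sense at any point of density at least $1$. It satisfies $|y_2(p)|\le re(r)$, and $e(r)\le(R/r)e(R)$ for $r\le R$.

\begin{lemma}\label{persist}
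Let $(p_j,t_j)$ be points of density at least $1$ of flows which are embedded before time $t_j$. Let $0\le a_j<R_j\le\frac12\sqrt{t_j}$. Suppose that $\Theta(p_j,t_j;\lambda r_j)\to2$ whenever $r_j\in(a_j,R_j]$ and $0<\lambda\le2$. If $e_j(R_j)\to0$, then $e_j\to0$ uniformly on $(a_j,R_j]$.
\end{lemma}

\Pf Otherwise, along a subsequence, $e_j$ exceeds a fixed $\eta\in(0,\phi/20]$ somewhere. Choose $r_j$ with $e_j(r_j)>\eta$ which is more than half the supremum of such radii. Then $e_j(r_j)\le2\eta$ for large $j$.

Rescale by $r_j^{-1}$ about the point of $E$ nearest to $p_j$. The points $p_j$ stay bounded and converge to some $p$. The limit flow has Gaussian ratios $2$ at $(p,0)$, so by Lemma \ref{planes} it is a static sum of two planes through $p$. On them $|y_2|\le2\eta$ in $B_1(p)$. By Lemma \ref{two}, $p\in E$ and the planes lie in $\{y_2=0\}$. Hence $e_j(r_j)\to0$, a contradiction. \QED

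\begin{proposition}\label{contact}
For small $\ep$, every contact point $(p,t^*)$ has the following properties.
\begin{enumerate}
\item $p$ is a point $x^*$ of $E$, and $e(r)=o(1)$ uniformly for $r\le\frac12\sqrt{t^*}$.
\item The tangent flow is unique and equals $P_\psi+P_{-\psi}$, with $\phi/2\le\psi\le2\phi$.
\item $s(t)\geq x^*$ for all $t<t^*$.
\item For every $k\in\R$ and $t<t^*$,
\begin{equation}\label{star}
\phi|k|\le\int_{\Sigma_t}|y_2-k\theta|\,\rho_{p,t^*}\,d\mu .
\end{equation}
\end{enumerate}
\end{proposition}

\Pf Consider a sequence of contact points with $\ep_j\to0$. Their Gaussian ratios lie between $2$ and $2+o(1)$ at all scales up to $r_j=\sqrt{t_j^*}$. Dilating about $p_j$ by $r_j^{-1}$, we get in the limit two static planes through the origin. The limit of the initial measures dominates them, so it has mass at least $2\pi r^2$ in every ball $B_r(0)$. By Proposition \ref{initial}(4), this forces $\ep_j+|z_1(p_j)|=o(r_j)$. Since $|y_2|\le C\ep_j$, we get $e_j(r_j/2)\to0$. Lemma \ref{persist} with $a_j=0$ gives the estimate in (1). Letting $r\to0$ in it shows that $p\in E$.

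Now fix a small $\ep$, so that the entropy is less than $3$ and $e(r)\le\phi/10$. By Lemmas \ref{planes} and \ref{two}, each tangent flow is some $P_\psi+P_{-\psi}$. The monotone quantity $L$ in (\ref{L}) tends to $2/\cos\psi$, so $\psi$ is unique. This proves (2).

If (3) failed, then $s(t)$ would stay below a number less than $x^*$ for $t$ near $t^*$. So $V$ would be a flow without boundary near $(p,t^*)$. Its tangent flow would be the part of $P_\psi+P_{-\psi}$ in $\{y_1\geq0\}$. But two half-planes meeting at an angle do not form a static Brakke flow.

Finally, $|y_2-k\theta|$ is a subsolution, so the integral in (\ref{star}) is nonincreasing. By (2) its limit as $t\to t^*$ is $2\psi|k|\geq\phi|k|$. \QED

From now on we write $Y=y_2/\ep$. This is a caloric function with $|Y|\le C$.

\begin{proposition}\label{limit}
Let $\ep_j\to0$.
\begin{enumerate}
\item Suppose that the flows are smooth and embedded on $[0,t_j)$, with $s_j\geq x_j$ there, and that $x_j\to x_\infty$ and $t_j\to t_\infty\in(0,T_1]$. Then $U^j_t\to P_\phi$ and $Y\to h$ locally smoothly for $0<t<t_\infty$, and $t_\infty\le t_1$.
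\item Every sequence of contact points subconverges to a point $(x_\infty,t_1)$ with $h(x_\infty,t_1)=0$.
\end{enumerate}
\end{proposition}

\Pf (1) Lemma \ref{flat} applies at unit scale, so $U^j_t\to P_\psi$. The initial surfaces tend to $P_\phi+P_{-\phi}$, and therefore $\psi=\phi$. The functions $Y$ converge to a bounded solution $\tilde h$ of the heat equation on $P_\phi$. For $z\in P_\phi\setminus E$, apply monotonicity to $|Y-h(z,0)|$ between the times $0$ and $t$, and let $j\to\infty$. This shows that $\tilde h(z,t)\to h(z,0)$ as $t\to0$. So $\tilde h=h$. Since $g>0$, we have $h\geq0$ on $E$ for $t<t_\infty$. By Lemma \ref{heat}, $t_\infty\le t_1$.

(2) Take $k=\ep$ and $t=0$ in (\ref{star}). Proposition \ref{initial}(3) gives
$$\phi\le\int_{\Sigma_0\cap B_C(0)}C(x_1^2+\ep)\,\rho_{x^*,t^*}\,d\mu\le C(t^*+\ep).$$
So $t^*\geq c$. The first inequality also shows that $|x^*|\le C$. Hence (1) applies to a subsequence. Put $h_\infty=h(x_\infty,t_\infty)$, and take $k=\ep h_\infty/\phi$ and $t=t^*-\tau$ in (\ref{star}). In the limit,
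$$|h_\infty|\le2\int_{P_\phi}|h(\cdot,t_\infty-\tau)-h_\infty|\,\rho_{x_\infty,t_\infty}\,d\mu\le C\sqrt\tau .$$
So $h_\infty=0$, and $t_\infty=t_1$. \QED

\section{The distance between the sheets}

The convergence in Proposition \ref{limit} says nothing at time $t^*$ itself, when the tip may be arbitrarily close to the contact point. Nevertheless the sign of $\partial_th$ persists.

\begin{theorem}\label{gap}
For small $\ep$, every contact point $(x^*,t^*)$ satisfies
$$\limsup_{t\uparrow t^*}\frac{g(x^*,t)}{t^*-t}>0 .$$
\end{theorem}

\Pf It suffices to prove this for large $j$ along a sequence of contact points with $\ep_j\to0$ which converges to some $(x_\infty,t_1)$. Put $\gamma=-\partial_th(x_\infty,t_1)>0$. We translate each contact point to $(0,0)$ and mostly omit the index $j$. By Proposition \ref{contact} and the bound $|y_2|\le C\ep$, Lemma \ref{flat} applies to the rescalings about $(0,0)$ at any scales $r_j\le\frac14\sqrt{t_1}$.

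Let $\mathcal P$ be the space of caloric functions
$$q=c_0+c_1x_2+c_2(|z_1|^2+2t)+c_3(|z_2|^2+2t).$$
On any plane $P_\psi$, these restrict to all the $\iota$-invariant polynomial solutions of the heat equation of parabolic degree at most $2$. Define
$$\|f\|_r=\sup_{U_{-r^2}}|f|\,e^{-|z|^2/8r^2}.$$
Note that $\Psi_r=e^{|z|^2/8r^2}$ at $t=-r^2$, and that
\begin{equation}\label{Psi}
e^{|z|^2/8r^2}\le\Psi_r\le2e^{|z|^2/4r^2}\qquad\hbox{for }-r^2\le t\le0 .
\end{equation}

Let $q_0\in\mathcal P$ restrict on $P_\phi$ to the parabolic Taylor polynomial of degree $2$ of $h$ at $(x_\infty,t_1)$. Its coefficients satisfy $2(c_2+c_3)=-\gamma$, and we put $M=|c_2|+|c_3|+1$. We shall construct $q_k\in\mathcal P$ and radii $r_k=\lambda^kr_0$ such that
\begin{equation}\label{ind}
\|Y-q_k\|_{r_k}\le r_k^{5/2},\qquad q_{k+1}-q_k=r_k^{5/2}\,\hat q_k(z/r_k,\,t/r_k^2).
\end{equation}
Here $\hat q_k\in\mathcal P$, and the absolute values of its coefficients have sum at most $C_0$. The constants $C_0$ and $\lambda<1/2$ are absolute and are fixed in Step 4. The radius $r_0$ is small and independent of $j$. We require
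\begin{equation}\label{r0}
C_0\sum_{k\geq0}r_k^{1/2}\le\min\{1,\gamma/8\},\qquad r_0^{3/4}\le\sqrt{t_1}/10 ,
\end{equation}
and we impose two more smallness conditions below. By (\ref{r0}), every $q_k$ will satisfy $|c_2|+|c_3|\le M$.

On $P_\phi$, at time $-r_0^2$, the Taylor remainder of $h$ is at most $Cr_0^3e^{|z|^2/8r_0^2}$. We take $r_0$ so small that $Cr_0^3\le\frac12r_0^{5/2}$. Then Proposition \ref{limit} and the bound $|Y|\le C$ give $\|Y-q_0\|_{r_0}\le r_0^{5/2}$ for large $j$.

Suppose that, for infinitely many $j$, the construction reaches some $q_k$, $k=k_j$, but cannot be continued. Write $r=r_k$ and $q=q_k$.

\medskip\noindent{\it Step 1. The lower order terms.} We claim that
\begin{equation}\label{low}
|c_0|\le C_1r^2,\qquad|c_1|\le C_1r ,
\end{equation}
where $C_1$ does not depend on $r_0$, $k$ or $j$. By Lemma \ref{flat}, along a subsequence $r^{-1}U_{-r^2}$ tends to some $P_\psi$ with $\psi\le2\phi$. We apply (\ref{star}) with the constant $\ep c_0/\psi$. Using the symmetry $\kappa$, we get
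\begin{align*}
\tfrac12|c_0|&\le2\int_{U_{-r^2}}\Big(|Y-q|+|q-c_0|+|c_0|\,\Big|1-\frac\theta\psi\Big|\Big)\rho_{0,0}\,d\mu\\
&\le C(r^2+|c_1|r)+o(1)|c_0| .
\end{align*}
Thus $|c_0|\le C'(r^2+|c_1|r)$. For any fixed $K$ and large $j$, the graph of $g$ at time $-r^2$ is defined over $[-Kr,Kr]$, and $0<g\le r$ there. Since $Y>0$ on this graph, (\ref{ind}) gives $K|c_1|r\le c_0+C(K)r^2$. The choice $K=2C'$ proves (\ref{low}). The argument works for any sequence of indices, so (\ref{low}) holds at all the scales $r_0,\dots,r_k$ when $j$ is large.

\medskip\noindent{\it Step 2. Growth of the height.} By (\ref{low}),
\begin{equation}\label{qbound}
|q|\le C_2(r^2+|z|^2)\qquad\hbox{for }-r^2\le t\le0 ,
\end{equation}
with $C_2$ independent of $r_0$. With (\ref{ind}) and the symmetry $\kappa$, this gives $|Y|\le Cr^2\Psi_r$ on all of $\Sigma_{-r^2}$. By the maximum principle this bound holds for $-r^2\le t<0$. The same is true at the scales $r_0,\dots,r_{k-1}$. Together with $|Y|\le C$, these estimates give
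\begin{equation}\label{growth}
|y_2|\le C\ep\,\min\big\{1,\ (|z|+\sqrt{-t}+r)^2\big\}\qquad\hbox{for all }t<0 .
\end{equation}
In (\ref{growth}) and in Step 3, $C$ may depend on $r_0$.

\medskip\noindent{\it Step 3. The boundary of $U$ is far away.} We claim that, for large $j$,
\begin{equation}\label{far}
|z|\geq r^{3/4}\quad\hbox{on }\partial U_t,\qquad-r^2\le t\le-\lambda^2r^2 .
\end{equation}
Put $t_0=-\lambda^2r^2/2$. By (\ref{growth}), $g\le C\ep r^{3/2}$ for $|x_2|\le r^{3/4}$ and $t\geq t_0$. Since $s\geq0$, the estimate (\ref{area}) gives $S(-r,t_0)\geq\phi|t_0|/8$. If $s(t_0)\le r^{3/4}$, we would also have $S(-r,t_0)\le C\ep r^{9/4}$, which is impossible for small $\ep$. Hence $s(t)>r^{3/4}$ for all $t\le t_0$.

Suppose that (\ref{far}) fails at a point $(iy,x)\in\partial U_t$. Rescale about $(x,t_0)$ by $\varrho^{-1}$, where $\varrho=\max\{|y|,r\}\le r^{3/4}$. On the time interval $(t_0-2\varrho^2,t_0)$, (\ref{growth}) gives
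$$|y_2|\le C\ep\,(r^{3/2}+|z-(0,x)|)\le C\ep\,(\varrho+|z-(0,x)|).$$
So Lemma \ref{flat} applies. If $|y|\geq r$, our point converges to $(\pm i,0)$ at a time in $[-1,0]$. This is impossible, since $(\pm i,0)$ lies on neither limit plane. If $|y|<r$, it is a bounded point of $\partial U$ at a rescaled time in $[-1,-\lambda^2/2]$. This also contradicts Lemma \ref{flat}.

\medskip\noindent{\it Step 4. The next polynomial.} Our last condition on $r_0$ is that $C_2(1+u)\le r^{1/2}e^{u/8}$ whenever $r\le r_0$ and $u\geq r^{-1/2}$. Put $G=r^{-5/2}(Y-q)$. Since $Y=0$ on $\partial U$, it follows from (\ref{Psi}), (\ref{qbound}) and (\ref{far}) that $|G|\le\Psi_r$ on $\partial U_t$ for $-r^2\le t\le-\lambda^2r^2$. By (\ref{ind}) the same holds on $U_{-r^2}$. The maximum principle gives
$$|G|\le\Psi_r\quad\hbox{on }U_t,\qquad-r^2\le t\le-\lambda^2r^2 .$$

Now rescale by $r^{-1}$. By Lemma \ref{flat} and interior estimates, $G$ subconverges locally smoothly to an $\iota$-invariant solution $G_\infty$ of the heat equation on $P_\psi\times(-1,-\lambda^2]$, with $|G_\infty|\le\Psi_1$. On $P_\psi$ the function $\Psi_1$ solves the heat equation for $t<1$. So convolution with the heat kernel extends $G_\infty$ to $t<1$, with the same bound.

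Let $\hat q\in\mathcal P$ restrict to the parabolic Taylor polynomial of degree $2$ of $G_\infty$ at $(0,0)$. There is an absolute constant $C_0$ which bounds the sum of the absolute values of its coefficients, and such that
$$|G_\infty-\hat q|\le C_0\lambda^3e^{|z|^2/8\lambda^2}\qquad\hbox{at }t=-\lambda^2 .$$
This follows from Taylor's theorem for $|z|\le1$, and from (\ref{Psi}) for $|z|\geq1$. We fix $\lambda$ so that $C_0\lambda^3\le\frac12\lambda^{5/2}$. On the rescaled flows we have smooth convergence on compact sets, and $|G|\le2e^{|z|^2/4}$ outside them. Hence $\|G-\hat q\|_\lambda\le\lambda^{5/2}$ for large $j$. So the construction can be continued with $\hat q_k=\hat q$, contrary to our assumption.

\medskip
Thus, for each large $j$, (\ref{ind}) holds for all $k$. The constant terms of the $q_k$ tend to $0$ by (\ref{low}), and consecutive ones differ by at most $C_0r_k^{5/2}$. So they are $O(r_k^{5/2})$. By (\ref{r0}), the sums $2(c_2+c_3)$ remain below $-\gamma/2$. By (\ref{growth}), $g(0,-r_k^2)=O(r_k^2)$. Evaluating (\ref{ind}) at the point of the graph of $g$ over $x_2=0$, we conclude that
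$$g(0,-r_k^2)\geq\ep\Big(\frac\gamma2\,r_k^2-O(r_k^{5/2})\Big).$$
\QED

\section{The singular flow}

Fix a small $\ep$. Let $\mathcal E$ be the set of $\mu\in I$ for which the flow from $\Sigma_0^{\ep,\mu}$ exists and is embedded on $[0,T_1]$.

\begin{lemma}\label{open}
The set $\mathcal E$ is open in $I$. If $\mu\notin\mathcal E$, let $T\le T_1$ be the supremum of the times up to which the flow is smooth and embedded. Then there is a contact point at time $T$. Outside some ball the curvature stays bounded as $t\to T$, and every point where it blows up is a contact point.
\end{lemma}

\Pf Let $\mu_j\to\mu$ and $p_j\to\infty$, and suppose that the flow for $\mu$ exists on $[0,T')$, with $T'<\infty$. By Proposition \ref{initial}(1) and (4), the surfaces $\Sigma_0^{\ep,\mu_j}-p_j$ subconverge smoothly to a union of disjoint planes of multiplicity one, possibly empty. On each interval $[0,t']$ with $t'<T'$, the flows have uniformly bounded curvature. So the limit flow is smooth with bounded curvature and flat initial data, and hence is static. Its densities are at most $1$ up to and including time $T'$. By \cite{Wh} and upper semicontinuity, up to time $T'$ the flows have bounded curvature and no double points near $p_j$.

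Smoothness and embeddedness can therefore be lost only in a compact set. With continuous dependence, this shows that $\mathcal E$ is open and that $T>0$. It also shows that at time $T$ there is either a double point or a point where the curvature blows up. A double point has density at least $2$. A point of blow-up has density greater than $1$ by \cite{Wh}, and this density is an integer by Lemma \ref{planes}. \QED

\begin{lemma}\label{ends}
For small $\ep$ we have $t_1/10\in\mathcal E$ and $5t_1\notin\mathcal E$.
\end{lemma}

\Pf The perturbation does not change the curve $\partial V$. So $g(\cdot,0)\le\ep\phi$, and $S(x,0)=\phi\mu+o(1)$ for bounded $x$.

Let $\mu=t_1/10$. If $\mu\notin\mathcal E$, there is a contact point. By Proposition \ref{limit}, $|x^*|\le C$ and $t^*=t_1+o(1)$. Proposition \ref{contact}(3) and (\ref{area}) with $r=1$ then give $S(x^*-1,0)\geq\phi t_1/8-o(1)$, a contradiction.

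Let $\mu=5t_1$, and suppose that $\mu\in\mathcal E$ for a sequence $\ep_j\to0$. By (\ref{St}), $S(0,t)\geq5\phi t_1-2\phi T_1-o(1)>0$ as long as $s(t)>0$. So $s>0$ on $[0,T_1]$. Proposition \ref{limit}(1) gives $T_1\le t_1$, which is false. \QED

\noindent{\it Proof of Theorem \ref{main}.} Let $\mu^*=\inf(I\setminus\mathcal E)$. By the last two lemmas, $\mu^*>t_1/10$ and $\mu^*\notin\mathcal E$. Consider the flow for $\mu^*$, with $T$ as in Lemma \ref{open}, and let $(x^*,T)$ be a contact point. By Proposition \ref{limit}, $T<T_1$.

Suppose that the curvature stays bounded as $t\to T$. Then the flow continues smoothly past $T$, and the contact point is a double point on $E$. Its preimages have $\sigma=0$, by Lemma \ref{signs}. So $x^*<s(T)$ and $g(x^*,T)=0$. Theorem \ref{gap} gives $\partial_tg(x^*,T)<0$. Hence $g(x^*,t)<0$ at some time $t\in(T,T_1)$. By continuous dependence, the same is true for $\mu$ slightly less than $\mu^*$. But such $\mu$ belong to $\mathcal E$, so $g>0$ for them by Lemma \ref{axis}.

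This contradiction shows that the curvature blows up at time $T$. By Lemma \ref{open} it does so at some point of $\C^2$, and all such points are contact points. Proposition \ref{contact}(2) identifies their tangent flows. The flow is embedded on $[0,T)$ by the definition of $T$. The bounds on the angle and the entropy follow from Proposition \ref{initial} and Lemma \ref{signs}. \QED

A {\it smooth blow-up flow} at a singular point $(p,T)$ is a locally smooth limit, for $t\le0$, of flows $r_j^{-1}(\Sigma_{t_j+r_j^2t}-p_j)$. Here $p_j\in\Sigma_{t_j}$, $(p_j,t_j)\to(p,T)$ and $r_j\to0$. We use the following case of \cite[Theorem 1.1]{LSS}. Let $\mathcal M$ be a smoothly immersed ancient Lagrangian Brakke flow in $\C^2$ which is exact and has uniformly bounded area ratios and Lagrangian angle. If a blow-down of $\mathcal M$ is a static union of two planes with distinct angles meeting along a line, then $\mathcal M$ is a translating soliton.

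\medskip\noindent{\it Proof of Theorem \ref{trans}.} Non-flat blow-up flows are obtained by rescaling at points where $|A|$ attains its maximum over $[0,t_j]$. These points stay bounded by Lemma \ref{open}.

Let $\mathcal M$ be any smooth non-flat blow-up flow at $(p,T)$. It is exact, since $\Sigma_t$ is simply connected, and its area ratios and angle are bounded. By Lemma \ref{planes} its blow-downs are sums of planes. There are at most two planes, by the entropy bound. There are at least two, since otherwise monotonicity would make $\mathcal M$ flat.

Choose $K_j\to\infty$ so slowly that the dilations about $(p_j,t_j)$ by $(K_jr_j)^{-1}$ converge to a blow-down of $\mathcal M$, and that $K_jr_j\to0$. Choose $R_j\to0$ so slowly that $K_jr_j=o(R_j)$, $e_j(R_j)\to0$ and $\Theta(p_j,t_j;2R_j)\to2$. This is possible because the tangent flow at $(p,T)$ is $P_\psi+P_{-\psi}$. By monotonicity, Lemma \ref{persist} applies with $a_j=K_jr_j/2$. Hence $e_j(K_jr_j)\to0$. By Lemma \ref{two}, the blow-down is $P_{\psi'}+P_{-\psi'}$ with $\phi/2\le\psi'\le2\phi$. The theorem of \cite{LSS} shows that $\mathcal M$ is a translating soliton. \QED

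\end{document}
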